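\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\End}{\operatorname{End}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\title{The connectedness problem for nest algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parskip=6pt
\maketitle

\begin{abstract}
We prove that the group of invertible elements of every nest algebra is connected. In particular, this holds for the upper triangular operators on $\ell^2(\mathbb N)$. We also factor each invertible element into exponentials of contractions, with a bound of optimal order on the number of factors that is independent of the nest and of the dimension.
\end{abstract}

\section{Introduction}
Let $V$ be a complex Hilbert space, and write $\End V$ for its algebra of bounded operators. A nest on $V$ is a totally ordered set $\cN$ of orthogonal projections that contains $0$ and $I$ and is closed under suprema and infima. Its nest algebra is
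$$\cT=\cT(\cN)=\{T\in\End V: TN=NTN\text{ for all }N\in\cN\},$$
and $\cT^\times$ denotes the group of those $T\in\cT$ that have an inverse in $\cT$. The basic example comes from a countable totally ordered set $J$ and the standard basis $(e_j)$ of $\ell^2(J)$. The initial segments of $J$ define a nest, whose algebra $\cT_J$ consists of the upper triangular operators: $\langle Te_j,e_k\rangle=0$ for $k>j$. The connectedness problem asks whether $\cT^\times$ is connected in the norm topology. It goes back to Knowles and Saeks \cite{KS}, and it is among the open problems in Davidson's book \cite{Dbook}. We show that the answer is yes.

\begin{thm}\label{main}
If $\cN$ is a nest on a separable Hilbert space, then $\cT(\cN)^\times$ is connected.
\end{thm}

Some history will explain the difficulty. The algebras $\cT_{\mathbb N}$ and $\cT_{\mathbb Z}$ are noncommutative analogs of $H^\infty$ of the disc, and they contain it. The invertible group of $H^\infty$ is disconnected, since $(1-z)^{\sqrt{-1}}$ is invertible but has no bounded logarithm. This suggested a negative answer, but Pitts \cite{Pitts} showed that an operator proposed as a counterexample lies in the identity component of $\cT_{\mathbb Z}^\times$. Davidson and Orr \cite{DO} proved connectedness for nests with no atoms of finite rank. Davidson, Orr and Pitts \cite{DOP} extended this to nests with no isolated atoms of finite rank, leaving $\cT_{\mathbb N}$ as the essential case. To our knowledge that case has remained open.

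Our starting point is the method by which Wu \cite{Wu}, following Lempert \cite{Lem}, solves the Dirichlet problem for flat hermitian metrics on Hilbert bundles. Given $T\in\cT_{\mathbb N}^\times$, multiply its $k$th superdiagonal by $z^k$. The result is an invertible holomorphic function $T(z)$ on the disc, and $T(z)^*T(z)$ is a flat metric whose boundary values are unitary conjugates of $P=T^*T$. Thus a triangular factorization $P=H^*H$ solves a Dirichlet problem with rotational symmetry. Wu moves the boundary data along the segment $(1-t)I+tP$, and estimates a variation of the metric after conjugating it by the holomorphic factor. His estimates use no compactness and do not involve $\dim V$.

We use the same segment and the same conjugation. Our boundary data are merely bounded, and the example from $H^\infty$ shows that the factors $H_t$ need not be norm continuous in $t$. Nevertheless they split $T$ into $m$ almost unitary pieces, whose rows and columns are $O(1/m)$ off the diagonal. After conjugating the pieces by suitable diagonal unitaries, these rows and columns partly cancel. In this way $T$ is joined, by a path of bounded length, to an operator with smaller off-diagonal rows and columns. The theorem of Marcus, Spielman and Srivastava \cite{MSS} allows us to move such an operator onto a small subset of the basis. Iterating, we obtain infinitely many disjoint representatives of the homotopy class of $T$, and an infinite repetition argument as in Kuiper's theorem \cite{Kuiper} shows that the class is trivial. Other connections between the Kadison--Singer problem and triangular operators were found by Paulsen and Raghupathi \cite{PR} and by Orr \cite{Orr}.

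Section \ref{pre} states the three theorems we quote and derives some lemmas from them. Section \ref{est} contains the estimates along the segment, and section \ref{pf} the proof of Theorem \ref{main}. In section \ref{fac} we remove the separability assumption and make the result quantitative.

\begin{thm}\label{quant}
There is an absolute constant $C$ with the following property. Let $\cN$ be a nest on any Hilbert space, $T\in\cT(\cN)^\times$, and $M=\max(\|T\|,\|T^{-1}\|)$. Then
$$T=e^{X_1}\cdots e^{X_n},\qquad X_i\in\cT(\cN),\quad \|X_i\|\le1,\quad n\le C(1+\log M).$$
\end{thm}

Any such factorization has $n\ge\log M$, so the order of the bound is optimal. The theorem has content already for triangular $d\times d$ matrices. There the velocity of $H_t$ is given by a triangular truncation, which leads to a bound with an extra factor $\log d$. Since matrix algebras over nest algebras are again nest algebras, it also follows that the topological $K_1$ group of every nest algebra vanishes.

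We expect that the elements of $\cT_J^\times$ with diagonal entries $1$ form a contractible group. Our proof does not show this, because the factorization is not continuous in parameters.

\section{Preliminary lemmas}\label{pre}
An interval of $\cN$ is a projection $B=N_2-N_1$ with $N_1<N_2$ in $\cN$. It is an atom if no element of $\cN$ lies strictly between $N_1$ and $N_2$. For every interval, the compression $T\mapsto BTB$ is multiplicative on $\cT$. In particular the diagonal entries $T_{jj}=\langle Te_j,e_j\rangle$ are multiplicative on $\cT_J$. We write $S\sim T$ if a norm continuous path in $\cT^\times$ joins $S$ to $T$. The elements $T\sim I$ form a subgroup.

We rely on the following three results. The first is Davidson's Similarity Theorem \cite{Dsim}; see also \cite[Chapter 13]{Dbook}.

\begin{thm}\label{sim}
Let $\theta:\cN\to\cN'$ be an order isomorphism of nests on separable Hilbert spaces, such that $N_2-N_1$ and $\theta(N_2)-\theta(N_1)$ have the same rank whenever $N_1<N_2$. For every $\varepsilon>0$ there is an invertible operator, within $\varepsilon$ of a unitary, that maps the range of each $N\in\cN$ onto the range of $\theta(N)$.
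\end{thm}

\begin{thm}[Davidson and Orr \cite{DO}]\label{cont}
If $\cN$ is a nest without atoms on a separable Hilbert space, then $\cT(\cN)^\times$ is connected.
\end{thm}

\begin{thm}[{\cite[Theorem 1.4]{MSS}}]\label{mss}
Let $v_1,\dots,v_n$ be independent random vectors in $\mathbb C^d$, each taking finitely many values. If $\sum\mathbb E\,v_jv_j^*=I$ and $\mathbb E\|v_j\|^2\le\varepsilon$ for all $j$, then $\|\sum v_jv_j^*\|\le(1+\sqrt\varepsilon)^2$ with positive probability.
\end{thm}

In $\cT_{\mathbb N}$ every positive invertible operator has a factorization $H^*H$, by the Gram--Schmidt process, and for this algebra Theorem \ref{mss} is the only outside result we need. For general nests exact factorization can fail \cite{Larson}. The following known substitute is enough.

\begin{lem}\label{approx}
Let $V$ be separable, $P\in\End V$ positive and invertible, and $\varepsilon>0$. There is $H\in\cT^\times$ with $\|H^*H-P\|<\varepsilon$.
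\end{lem}
\begin{proof}
The subspaces $P^{1/2}NV$, $N\in\cN$, are the ranges of a nest. Theorem \ref{sim} gives an invertible $S$, as close to a unitary as we wish, with $SP^{1/2}NV=NV$ for all $N$. Take $H=SP^{1/2}$.
\end{proof}

For invertible $H$ and $K$, polar decomposition gives
\begin{equation}\label{quot}
\|HK^{-1}\|=\|(H^*H)^{1/2}(K^*K)^{-1/2}\|.
\end{equation}
So the norm of $HK^{-1}$ is a continuous function of $H^*H$ and $K^*K$.

\begin{lem}\label{subdiv}
Let $V$ be separable, $T\in\cT^\times$, $\|T^{\pm1}\|\le M$, and let $m>2\log_2M$ be an integer. Then $T=a_m\cdots a_1$ with $a_i\in\cT^\times$ and $\|a_i^{\pm1}\|<\sqrt2$.
\end{lem}
\begin{proof}
Put $H_0=I$ and $H_m=T$. For $0<i<m$ choose $H_i\in\cT^\times$ with $H_i^*H_i$ close to $(T^*T)^{i/m}$. Since $M^{1/m}<\sqrt2$, the operators $a_i=H_iH_{i-1}^{-1}$ have the required bounds by \eqref{quot}.
\end{proof}

The next two lemmas concern $V=\ell^2(J)$. The first is a simultaneous form of Theorem \ref{mss}; for related statements see \cite{RS,Bownik}. The second follows from it by repeated halving, a device used in \cite{NOU}.

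\begin{lem}\label{half}
Let $0<\delta\le1$, and let $A_1,A_2,\dots$ be contractions on $\ell^2(J)$ with $\sum_l\|A_le_j\|^2\le\delta$ for every $j$. There is a diagonal operator $S$ with entries $\pm1$ such that $\|A_lSA_l^*\|\le5\sqrt\delta$ for all $l$.
\end{lem}
\begin{proof}
Suppose first that $J$ and the family $(A_l)$ are finite. We work in a direct sum of copies of $\ell^2(J)$ indexed by the pairs $(l,\pm)$. Let $s_j$ and $\xi_{lj}$ be independent uniformly distributed signs. Let $v_j$ have component $\sqrt2\,\xi_{lj}A_le_j$ in the summand $(l,s_j)$ and component $0$ in the summand $(l,-s_j)$, for every $l$. Then $\|v_j\|^2\le2\delta$. The operator $\Sigma=\sum_j\mathbb E\,v_jv_j^*$ is block diagonal with blocks $A_lA_l^*$, so $\Sigma\le I$.

Write $I-\Sigma$ as a finite sum of terms $ww^*$ with $\|w\|^2\le2\delta$, and adjoin these $w$ as constant random vectors. By Theorem \ref{mss}, for some outcome
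$$\sum_jv_jv_j^*-\Sigma\le\big((1+\sqrt{2\delta})^2-1\big)I\le5\sqrt\delta\,I.$$
If $S$ has the entries $s_j$, the diagonal block $(l,\pm)$ of the left side is $\pm A_lSA_l^*$. This proves the finite case.

In general, exhaust $J$ by finite sets, with coordinate projections $q_n$. Apply the finite case to $q_nA_lq_n$, $l\le n$, and extend the signs by $1$ to get $S_n$. Along a subsequence every entry of $S_n$ stabilizes, so $S_n\to S$ strongly. Then $q_nA_lq_nS_nq_nA_l^*q_n\to A_lSA_l^*$ strongly, and the bound persists.
\end{proof}

\begin{lem}\label{sample}
Let $0<\eta\le1$ and $\delta=\eta^2/2000$. Let $R_0,R_1,\dots$ be positive contractions on $\ell^2(J)$ with $\|R_le_j\|^2\le8^{-l}\delta$ for all $l,j$. There are mutually orthogonal diagonal projections $\Pi_0,\Pi_1,\dots$ such that $W_k=2^{k+1}\Pi_k$ satisfies
$$\|R_l(W_k-I)R_l\|\le\eta\qquad\text{whenever }l\ge k-1.$$
\end{lem}
\begin{proof}
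We construct diagonal projections $I=Q_0\ge Q_1\ge\cdots$ with
\begin{equation}\label{ind}
\|R_l(2^kQ_k-I)R_l\|\le(1-2^{-k})\eta\qquad\text{for }l\ge k-1.
\end{equation}
Suppose $Q_k$ is given. By \eqref{ind}, the operators $A_l=2^{(k-1)/2}R_lQ_k$ with $l\ge k-1$ are contractions. Moreover
$$\sum_l\|A_le_j\|^2\le 2^{k-1}\cdot\tfrac87\cdot8^{1-k}\delta\le5\cdot4^{-k}\delta.$$
Lemma \ref{half} provides signs $S$ such that, for these $l$,
$$\|R_l\,2^kQ_kS\,R_l\|=2\|A_lSA_l^*\|\le10\cdot2^{-k}\sqrt{5\delta}=2^{-k-1}\eta.$$
Put $Q_{k+1}=Q_k(I+S)/2$ and $\Pi_k=Q_k(I-S)/2$. Then $2^{k+1}Q_{k+1}$ and $W_k$ are the two operators $2^kQ_k\pm2^kQ_kS$. This gives \eqref{ind} for $k+1$, as well as the estimate for $W_k$.
\end{proof}

Weights with this property preserve invertibility, however large their norms are.

\begin{lem}\label{weight}
Let $R,W,X\in\End V$ satisfy $0\le R\le I$, $W\ge0$ and $\|X\|\le K$, where $K\ge1$. Suppose that $I+RXR$ has an inverse of norm at most $4$, and that $\|R(W-I)R\|\le1/(10K^2)$. Then $I+W^{1/2}RXRW^{1/2}$ has an inverse in $\End V$ of norm at most $21K^2$.
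\end{lem}
\begin{proof}
If $I+AB$ is invertible, so is $I+BA$, with inverse $I-B(I+AB)^{-1}A$. Taking $A=R$ and $B=XR$ gives $\|(I+XR^2)^{-1}\|\le5K$. Since $\|XRWR-XR^2\|\le1/(10K)$, we get $\|(I+XRWR)^{-1}\|\le10K$. Now take $A=XRW^{1/2}$ and $B=W^{1/2}R$, and use $\|W^{1/2}R\|^2\le2$.
\end{proof}

\section{A priori estimates}\label{est}
In this section $V=\ell^2(J)$. Let $E_j^-$, $p_j$ and $E_j^+$ be the projections onto the closed spans of the $e_k$ with $k<j$, $k=j$ and $k>j$, respectively. For $X\in\End V$ put
$$c(X)=\sup_j\|E_j^-Xe_j\|,\qquad r(X)=\sup_j\|E_j^+X^*e_j\|,\qquad\rho(X)=\sup_j\|Xp_j-p_jX\|.$$
These seminorms vanish on diagonal operators. The norm of $Xp_j-p_jX$ is the larger of $\|(I-p_j)Xe_j\|$ and $\|(I-p_j)X^*e_j\|$. Hence $c(X),r(X)\le\rho(X)\le\|X\|$, and
$$\rho(X)=\max(c(X),r(X))\qquad\text{for }X\in\cT_J.$$
Also $\rho(X^*)=\rho(X)$ and $\rho(XY)\le\|X\|\rho(Y)+\rho(X)\|Y\|$. Let
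$$\cU=\{T\in\cT_J^\times:\ \|T\|<2,\ \|T^{-1}\|<2,\ T_{jj}=1\text{ for all }j\}.$$
Our aim is to reduce $\rho$ without leaving $\cU$.

\begin{thm}\label{thin}
There is an absolute constant $C_0$ such that for each $T\in\cU$ there is a $C_0$-Lipschitz path $\gamma:[0,1]\to\cU$ with
$$\gamma(0)=T,\qquad\rho(\gamma(t))\le C_0\,\rho(T)\ \text{ for all }t,\qquad\rho(\gamma(1))\le\rho(T)/8.$$
\end{thm}

The first step is to control a triangular factor by the metric it defines.

\begin{lem}\label{elem}
If $X\in\cT_J$ and $Y\in\End V$, then
\begin{equation}\label{leib}
c(X^*Y)\le\|X\|c(Y),\qquad c(YX)\le\|Y\|c(X)+\|X\|c(Y).
\end{equation}
If $H\in\cT_J^\times$ and $\|H^{\pm1}\|\le2$, then
$$c(H^{-1})\le4c(H),\quad c(H)\le2c(H^*H),\quad\rho(H^{-1})\le4\rho(H),\quad\rho(H)\le10\rho(H^*H).$$
\end{lem}
\begin{proof}
The inequalities \eqref{leib} follow from $E_j^-X^*=E_j^-X^*E_j^-$ and $Xe_j=E_j^-Xe_j+X_{jj}e_j$. Next, $|H_{jj}|\ge1/2$, and
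$$0=E_j^-H^{-1}He_j=H^{-1}E_j^-He_j+H_{jj}E_j^-H^{-1}e_j.$$
This gives the bound on $c(H^{-1})$. The bound on $c(H)$ is \eqref{leib} applied to $H=(H^{-1})^*(H^*H)$. The bound on $\rho(H^{-1})$ follows from $[H^{-1},p_j]=-H^{-1}[H,p_j]H^{-1}$. Finally,
$$E_j^+H^*He_j=H_{jj}E_j^+H^*e_j+E_j^+H^*E_j^-He_j,$$
so $r(H)\le2\big(\rho(H^*H)+2c(H)\big)\le10\rho(H^*H)$.
\end{proof}

We now subdivide the segment from $I$ to $T^*T$. Two features of the straight segment matter. The norms of the pieces multiply to the norm of $T$, up to an arbitrarily small error. Also, the columns of the pieces are controlled by the columns of $T$ alone.

\begin{lem}\label{segment}
Let $C_1=25000$, $T\in\cU$ and $m\ge1$. Then $T=a_m\cdots a_1$, where $a_i\in\cT_J^\times$,
\begin{equation}\label{prod}
\prod_i\max(1,\|a_i\|)<2,\qquad\prod_i\max(1,\|a_i^{-1}\|)<2,
\end{equation}
and $c(a_i)\le C_1c(T)/m$, $\ \rho(a_i)\le C_1\rho(T)/m$.
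\end{lem}
\begin{proof}
We may assume $T\ne I$, so that $c(T)>0$. Let $P=T^*T$, $f_i(\lambda)=1+(\lambda-1)i/m$ and $P_i=f_i(P)$. Put $H_0=I$ and $H_m=T$. For $0<i<m$, Lemma \ref{approx} gives $H_i\in\cT_J^\times$ with $\|H_i^*H_i-P_i\|<\varepsilon$. We show that $a_i=H_iH_{i-1}^{-1}$ works if $\varepsilon$ is small enough.

The least and greatest points of the spectrum of $P$ are $\lambda_-=\|T^{-1}\|^{-2}$ and $\lambda_+=\|T\|^2$. As $T$ and $T^{-1}$ have diagonal entries $1$, we have $1/4<\lambda_-\le1\le\lambda_+<4$. The function $f_i/f_{i-1}$ is increasing on $(0,\infty)$ and equals $1$ at $1$. Therefore
$$\|P_i^{1/2}P_{i-1}^{-1/2}\|^2=\frac{f_i(\lambda_+)}{f_{i-1}(\lambda_+)}\ge1,\qquad
\|P_{i-1}^{1/2}P_i^{-1/2}\|^2=\frac{f_{i-1}(\lambda_-)}{f_i(\lambda_-)}\ge1.$$
The products of these numbers over $i$ are $\lambda_+$ and $1/\lambda_-$. By \eqref{quot}, the inequalities \eqref{prod} hold for small $\varepsilon$. In particular $\|a_i^{\pm1}\|\le2$ and $\|H_i^{\pm1}\|\le2$.

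Let $Y_i=H_i^*H_i-H_{i-1}^*H_{i-1}$, which is within $2\varepsilon$ of $(P-I)/m$. We have $\|P-I\|<3$, $c(P)\le2c(T)$ and $\rho(P)\le4\rho(T)$. So for small $\varepsilon$ we get $\|Y_i\|\le3/m$ and
\begin{align*}
c(H_i^*H_i)&\le3c(T),&c(Y_i)&\le3c(T)/m,\\
\rho(H_i^*H_i)&\le5\rho(T),&\rho(Y_i)&\le5\rho(T)/m.
\end{align*}
Lemma \ref{elem} gives $c(H_i^{-1})\le24c(T)$ and $\rho(H_i^{-1})\le200\rho(T)$. Conjugating the increment $Y_i$ by the factor, we obtain
$$a_i^*a_i=I+(H_{i-1}^{-1})^*\,Y_i\,H_{i-1}^{-1}.$$
Hence \eqref{leib} and the product rule for $\rho$ yield
$$c(a_i^*a_i)\le2(3\cdot24+2\cdot3)\frac{c(T)}m=\frac{156\,c(T)}m,\qquad
\rho(a_i^*a_i)\le(12\cdot200+4\cdot5)\frac{\rho(T)}m=\frac{2420\,\rho(T)}m.$$
One more application of Lemma \ref{elem} gives the bounds on $c(a_i)$ and $\rho(a_i)$.
\end{proof}

The bounds on each piece are unchanged if we conjugate it by a diagonal unitary. We use this freedom to produce cancellation.

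\begin{lem}\label{signs}
Let $a_1,\dots,a_m\in\cT_J$ satisfy $\prod\max(1,\|a_i\|)\le2$. For diagonal unitaries $D=(D_1,\dots,D_m)$, put $b_i=D_ia_iD_i^*$ and $T_D=b_m\cdots b_1$. Then $c(T_D)\le2\sum c(a_i)$ for every $D$, and for some $D$ with entries $\pm1$,
\begin{equation}\label{sqrt}
c(T_D)\le2\Big(\sum c(a_i)^2\Big)^{1/2}.
\end{equation}
Both statements also hold with $r$ in place of $c$, for a possibly different choice of signs.
\end{lem}
\begin{proof}
We have $b_ie_j=(a_i)_{jj}e_j+\overline{(D_i)_{jj}}\,D_iE_j^-a_ie_j$, and each $b_i$ preserves $E_j^-V$. It follows that
$$E_j^-T_De_j=\sum_{i=1}^m\overline{(D_i)_{jj}}\;v_{ij},\qquad
v_{ij}=\Big(\prod_{l<i}(a_l)_{jj}\Big)\,b_m\cdots b_{i+1}D_iE_j^-a_ie_j.$$
Since $\|v_{ij}\|\le2c(a_i)$, the first claim follows.

The vectors $v_{ij}$ depend only on the entries $(D_l)_{kk}$ with $k<j$. If $J$ is finite, we can therefore choose the signs in increasing order of $j$. The average of $\|\sum_i\pm v_{ij}\|^2$ over all signs is $\sum_i\|v_{ij}\|^2$, and we take a choice that does not exceed the average. This proves \eqref{sqrt} for finite $J$.

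For infinite $J$, let $q_n$ be the projections of an exhaustion by finite sets. The operators $q_na_iq_n$ are triangular, and compression increases neither the norm nor $c$. Choose signs for them, and pass to a subsequence along which each sign stabilizes. The factors are bounded and converge strongly, so their products converge strongly to some $T_D$, which satisfies \eqref{sqrt}.

For $r$, take adjoints and reverse both the order of $J$ and the order of the factors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thin}]
Let $C_2=2C_1$ and $m=64C_2^4$. Factor $T$ by Lemma \ref{segment}, and choose signs $D$ satisfying \eqref{sqrt}. Put
$$D_i(t)=\exp\big(\sqrt{-1}\,\pi t(I-D_i)/2\big),\qquad0\le t\le1.$$
The path $T_{D(t)}$ starts at $T$, and its diagonal is constant. By \eqref{prod} it stays in $\cU$ and is $4\pi m$-Lipschitz. By Lemma \ref{signs}, along this path
\begin{equation}\label{along}
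c(T_{D(t)})\le C_2\,c(T),\qquad\rho(T_{D(t)})\le C_2\,\rho(T),
\end{equation}
and the endpoint $T'$ satisfies $c(T')\le C_2\,c(T)/\sqrt m$.

Repeat the construction starting from $T'$, this time choosing the signs for $r$. The bounds \eqref{along} hold with $T'$ in place of $T$, so the new endpoint $T''$ satisfies
$$c(T'')\le C_2\,c(T')\le\frac{C_2^2}{\sqrt m}\,\rho(T),\qquad
r(T'')\le\frac{C_2}{\sqrt m}\,\rho(T')\le\frac{C_2^2}{\sqrt m}\,\rho(T).$$
Thus $\rho(T'')\le\rho(T)/8$. The concatenation of the two paths has the required properties with $C_0=8\pi m$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pf}
The main case is the following.

\begin{lem}\label{core}
If $T\in\cU$, then $T\sim I$ in $\cT_J^\times$.
\end{lem}
\begin{proof}
Fix an integer $L\ge4C_0$, and let
$$K=6(L+1),\qquad\eta=1/(10K^2),\qquad\delta=\eta^2/2000.$$
After finitely many applications of Theorem \ref{thin}, we may assume $C_0\rho(T)\le\delta$. Further applications give $T_0=T,T_1,T_2,\dots$ and $C_0$-Lipschitz paths $\gamma_k$ in $\cU$ from $T_k$ to $T_{k+1}$, with $\rho(\gamma_k(t))\le8^{-k}\delta$.

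We first replace $\gamma_k$ by a polygon. Let $A_{k,i}=\gamma_k(i/L)-I$ for $0\le i\le L$, and let $A_k(t)$ be the piecewise linear path with $A_k(i/L)=A_{k,i}$. Each $I+A_k(t)$ is within $1/4$ of an element of $\cU$, so it has an inverse of norm at most $4$. Define $R_k\ge0$ by
$$R_k^2=\frac1K\sum_{i=0}^L\big(|A_{k,i}|+|A_{k,i}^*|\big),\qquad\text{where }|A|=(A^*A)^{1/2}.$$
Since $\|A_{k,i}\|\le3$, each $R_k$ is a contraction. The operator $A=A_{k,i}$ has zero diagonal, so $\langle|A|e_j,e_j\rangle\le\|Ae_j\|\le8^{-k}\delta$, and likewise for $A^*$. Hence $\|R_ke_j\|^2\le8^{-k}\delta$.

From $|A|,|A^*|\le KR_k^2$ we get $|A|^{1/2}=YR_k$ and $|A^*|^{1/2}=R_kY'$ with $\|Y\|,\|Y'\|\le\sqrt K$. If $A=U|A|$ is the polar decomposition, then $A=|A^*|^{1/2}U|A|^{1/2}=R_kY'UYR_k$. By linear interpolation,
$$A_k(t)=R_kX_k(t)R_k,$$
where $\|X_k(t)\|\le K$ and $X_k$ is $2KL$-Lipschitz. The operators $R_k$ and $X_k(t)$ need not be triangular; they serve only for estimates.

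Next we move the polygons onto separate parts of the basis. Let $\Pi_k$ and $W_k$ be given by Lemma \ref{sample}, and put
$$g_k=I+W_k^{1/2}(T_k-I)W_k^{1/2}.$$
The condition $\|R(W-I)R\|\le\eta$ is convex in $W$. So with $W(t)=(1-t)I+tW_0$, Lemma \ref{weight} shows that
\begin{equation}\label{first}
I+W(t)^{1/2}(T-I)W(t)^{1/2}
\end{equation}
is a continuous path from $T$ to $g_0$ of operators invertible in $\End V$. Similarly, let
$$Z_k(t)=\cos(\pi t/2)\,W_k^{1/2}+\sin(\pi t/2)\,W_{k+1}^{1/2},\qquad\Gamma_k(t)=I+Z_k(t)A_k(t)Z_k(t).$$
The path $\Gamma_k$ runs from $g_k$ to $g_{k+1}$. As $\Pi_k\Pi_{k+1}=0$, the square of $Z_k(t)$ is a convex combination of $W_k$ and $W_{k+1}$. Both weights satisfy the estimate of Lemma \ref{sample} with $l=k$, so Lemma \ref{weight} gives $\|\Gamma_k(t)^{-1}\|\le21K^2$. Furthermore,
$$\Gamma_k=I+(Z_kR_k)X_k(Z_kR_k)^*,\qquad\|W_k^{1/2}R_k\|,\ \|W_{k+1}^{1/2}R_k\|\le\sqrt2.$$
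Therefore the paths $\Gamma_k$ and $\Gamma_k^{-1}$ are bounded and Lipschitz, uniformly in $k$.

The weights are diagonal, so the path \eqref{first} and all the $\Gamma_k$ lie in $\cT_J$. Their inverses do too. Indeed, along a continuous path in $\cT_J$ of operators invertible in $\End V$, the set of parameters where the inverse belongs to $\cT_J$ is closed, and it is open by the Neumann series. Our paths follow one another starting from $T\in\cT_J^\times$, so they all stay in $\cT_J^\times$. In particular $T\sim g_0$.

It remains to show $g_0\sim I$. Say that an operator $g$ is carried by a projection $\Pi$ if $g-I=\Pi(g-I)\Pi$. This property passes to products and inverses. The operator $g_k$ is carried by $\Pi_k$, so the $g_k$ commute, and
$$G=g_0\,g_1^{-1}g_2\,g_3^{-1}\cdots$$
is a well defined block diagonal element of $\cT_J^\times$. The path
$$\Phi_k(t)=\big(\Gamma_k(t)g_{k+1}^{-1}\big)^{(-1)^k}$$
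is carried by $\Pi_k+\Pi_{k+1}$, and it runs from $g_k^{(-1)^k}g_{k+1}^{(-1)^{k+1}}$ to $I$. For $k$ of a fixed parity, the projections $\Pi_k+\Pi_{k+1}$ are mutually orthogonal. Because our bounds are uniform in $k$, the two block diagonal products
$$\prod_{k\text{ even}}\Phi_k(t)\qquad\text{and}\qquad\prod_{k\text{ odd}}\Phi_k(t)$$
are Lipschitz paths in $\cT_J^\times$. The first joins $G$ to $I$, and the second joins $g_0^{-1}G$ to $I$. Hence $g_0\sim I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider first $\cT_J$. By Lemma \ref{subdiv} it suffices to treat $a\in\cT_J^\times$ with $\|a^{\pm1}\|<\sqrt2$. Let $d$ be the diagonal part of $a$. Then $d^{-1}$ is the diagonal part of $a^{-1}$, so $\|d^{\pm1}\|<\sqrt2$ and $d^{-1}a\in\cU$. Since $d$ has a bounded diagonal logarithm, Lemma \ref{core} gives $a\sim I$. Thus $\cT_J^\times$ is connected for every countable totally ordered set $J$.

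Now let $\cN$ be any nest on a separable space $V$. Call two elements of $\cN$ equivalent if there is no atom between them. Each equivalence class is an order interval, and it contains its infimum $N_1$ and its supremum $N_2$. When $N_1<N_2$, call $N_2-N_1$ a continuous block. By a block we mean an atom or a continuous block. The blocks are mutually orthogonal, hence countable in number, and they are totally ordered by their position in $\cN$. Let $Q$ be their sum.

We reduce to the case $Q=I$. Every interval of $\cN$ either contains an atom or lies in a continuous block. So $N\mapsto NQ$ is an order isomorphism from $\cN$ onto a nest on $QV$. If $(N_2-N_1)Q$ has finite rank, then only finitely many elements of $\cN$ lie between $N_1$ and $N_2$. In that case $N_2-N_1$ is a finite sum of atoms and equals $(N_2-N_1)Q$. The isomorphism therefore preserves ranks, and by Theorem \ref{sim} the two nest algebras are similar. We may thus assume that the blocks sum to $I$.

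With $B,B'$ ranging over the blocks, let
$$\mathcal A=\{X:B'XB=0\text{ for }B'>B\},\qquad\mathcal K=\{X:B'XB=0\text{ for }B'\ge B\}.$$
The map $\Delta(X)=\sum_BBXB$ is a contractive unital homomorphism on $\mathcal A$, with kernel $\mathcal K$. Clearly $\cT\subset\mathcal A$ and $\Delta(\cT)\subset\cT$. Also $\mathcal K\subset\cT$: if $N\in\cN$ and $BN\ne0$, then $(I-N)B'=0$ for all $B'<B$. Choose an ordered orthonormal basis in each block, and order the union $J$ of these bases compatibly with the order of the blocks. Then $\mathcal K\subset\cT_J\subset\mathcal A$ as well.

Given $T\in\cT^\times$, put $T'=\Delta(T)^{-1}T$. Both $T'$ and its inverse lie in $I+\mathcal K$, so $T'\in\cT_J^\times$. Take a path $S_t$ in $\cT_J^\times$ from $T'$ to $I$. The path $\Delta(S_t)^{-1}S_t$ has the same endpoints, and it lies in $I+\mathcal K$ together with its inverse. Hence $T'\sim I$ in $\cT^\times$.

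Finally consider $\Delta(T)$. Let $E$ be the sum of the continuous blocks; it commutes with $\cN$ and with $\Delta(T)$. On $(I-E)V$, the operator $\Delta(T)$ is invertible in the von Neumann algebra $\prod\End(BV)$, the product being over the atoms. This algebra is contained in $\cT$, and its invertible group is connected by polar decomposition and the spectral theorem. On $EV$, the operator $\Delta(T)$ is invertible in the algebra of the nest $\{NE:N\in\cN\}$. Each interval of this nest overlaps a continuous block, so the nest has no atoms, and Theorem \ref{cont} applies. The direct sum of the two resulting paths joins $\Delta(T)$ to $I$ in $\cT^\times$. Therefore $T\sim I$.
\end{proof}

\section{Factorization into exponentials}\label{fac}
The uniformity in Theorem \ref{quant} comes from applying Theorem \ref{main} to a direct sum.

\begin{proof}[Proof of Theorem \ref{quant}]
Suppose first that $V$ is separable. The finite products of elements $e^X$, with $X\in\cT$ and $\|X\|\le1$, form an open subgroup of $\cT^\times$. By Theorem \ref{main} this subgroup is all of $\cT^\times$. Let $\ell(T)$ be the least number of factors needed for $T$.

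We claim that $\ell(T)$ is bounded by an absolute constant $n_0$ when $\|T^{\pm1}\|\le2$. If not, there are nests $\cN_k$ on separable spaces $V_k$, and $T_k\in\cT(\cN_k)^\times$, with $\|T_k^{\pm1}\|\le2$ and $\ell(T_k)\ge k$. On $\bigoplus_kV_k$, the identity and the projections
$$I_{V_1}\oplus\cdots\oplus I_{V_{k-1}}\oplus N\oplus0\oplus\cdots,\qquad N\in\cN_k,\quad k\ge1,$$
form a nest. The operator $\bigoplus T_k$ is invertible in its algebra, so it is a product of some number $n$ of exponentials of contractions in that algebra. Compression to $V_k$ is a contractive unital homomorphism into $\cT(\cN_k)$. Hence $\ell(T_k)\le n$ for every $k$, a contradiction. The claim and Lemma \ref{subdiv} give
\begin{equation}\label{length}
\ell(T)\le n_0(1+2\log_2M).
\end{equation}

Now let $V$ be arbitrary. For each $x\in V$ the set $\{Nx:N\in\cN\}$ is separable, because
$$\|Nx-N'x\|^2=\big|\,\|Nx\|^2-\|N'x\|^2\big|.$$
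Applying $T$, $T^*$ and the elements of $\cN$ repeatedly, we see that $x$ lies in a separable subspace that reduces all of these operators. By Zorn's lemma, $V$ is an orthogonal sum of such subspaces $V_\lambda$. On each of them $\cN$ restricts to a nest, and $T$ restricts to an invertible element of its algebra, with $\|(T|_{V_\lambda})^{\pm1}\|\le M$. By \eqref{length}, after adding zero exponents if necessary,
$$T|_{V_\lambda}=e^{X_{1,\lambda}}\cdots e^{X_{n,\lambda}}$$
with one value of $n\le n_0(1+2\log_2M)$ for all $\lambda$. The operators $X_i=\bigoplus_\lambda X_{i,\lambda}$ are contractions in $\cT(\cN)$, and $T=e^{X_1}\cdots e^{X_n}$.
\end{proof}

\begin{thebibliography}{NOU16}

\bibitem[Bow24]{Bownik} M. Bownik, \emph{Selector form of Weaver's conjecture, Feichtinger's conjecture, and frame sparsification}, preprint, 2024.

\bibitem[Dav84]{Dsim} K. R. Davidson, \emph{Similarity and compact perturbations of nest algebras}, J. Reine Angew. Math. \textbf{348} (1984), 72--87.

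\bibitem[Dav88]{Dbook} K. R. Davidson, \emph{Nest algebras}, Pitman Research Notes in Mathematics, vol. 191, Longman, 1988.

\bibitem[DO95]{DO} K. R. Davidson and J. L. Orr, \emph{The invertibles are connected in infinite multiplicity nest algebras}, Bull. London Math. Soc. \textbf{27} (1995), 155--161.

\bibitem[DOP95]{DOP} K. R. Davidson, J. L. Orr, and D. R. Pitts, \emph{Connectedness of the invertibles in certain nest algebras}, Canad. Math. Bull. \textbf{38} (1995), 412--420.

\bibitem[KS84]{KS} G. J. Knowles and R. Saeks, \emph{On the structure of invertible operators in a nest-subalgebra of a von Neumann algebra}, Topics in operator theory, systems and networks, Oper. Theory Adv. Appl., vol. 12, Birkh\"auser, 1984.

\bibitem[Kui65]{Kuiper} N. H. Kuiper, \emph{The homotopy type of the unitary group of Hilbert space}, Topology \textbf{3} (1965), 19--30.

\bibitem[Lar85]{Larson} D. R. Larson, \emph{Nest algebras and similarity transformations}, Ann. of Math. (2) \textbf{121} (1985), 409--427.

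\bibitem[Lem17]{Lem} L. Lempert, \emph{Noncommutative potential theory}, Anal. Math. \textbf{43} (2017), 603--627.

\bibitem[MSS15]{MSS} A. W. Marcus, D. A. Spielman, and N. Srivastava, \emph{Interlacing families II: Mixed characteristic polynomials and the Kadison--Singer problem}, Ann. of Math. (2) \textbf{182} (2015), 327--350.

\bibitem[NOU16]{NOU} S. Nitzan, A. Olevskii, and A. Ulanovskii, \emph{Exponential frames on unbounded sets}, Proc. Amer. Math. Soc. \textbf{144} (2016), 109--118.

\bibitem[Orr15]{Orr} J. L. Orr, \emph{The maximal two-sided ideals of nest algebras}, J. Operator Theory \textbf{73} (2015), 407--416.

\bibitem[Pit92]{Pitts} D. R. Pitts, \emph{A note on the connectedness problem for nest algebras}, Proc. Amer. Math. Soc. \textbf{114} (1992), 181--183.

\bibitem[PR08]{PR} V. I. Paulsen and M. Raghupathi, \emph{Some new equivalences of Anderson's paving conjectures}, Proc. Amer. Math. Soc. \textbf{136} (2008), 4275--4282.

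\bibitem[RS21]{RS} M. Ravichandran and N. Srivastava, \emph{Asymptotically optimal multi-paving}, Int. Math. Res. Not. IMRN (2021).

\bibitem[Wu18]{Wu} K.-R. Wu, \emph{A Dirichlet problem in noncommutative potential theory}, arXiv:1804.05278.

\end{thebibliography}

\end{document}
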